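# The Query Complexity of Local Search on Every Graph: Randomized, Quantum, and in Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the number of queries needed to find a local minimum of a function on a known graph with $N$ vertices and maximum degree $\Delta$. Tight randomized and quantum bounds have been available only for special families, such as grids and hypercubes. We determine both complexities on every graph, as well as the randomized complexity for every number of rounds, up to a factor $\Delta\cdot\mathrm{polylog}\,N$. The answers are explicit combinatorial parameters of the graph. In particular, on graphs of polylogarithmic degree, the randomized complexity equals the fractional Hadwiger number up to logarithmic factors.

With no assumption on the degree, we show that treewidth $\mathrm{tw}$ forces $\widetilde\Omega(\mathrm{tw}^{1/2})$ randomized queries and $\widetilde\Omega(\mathrm{tw}^{1/3})$ quantum queries. These exponents are optimal; the previous ones were $1/4$ and $1/8$.

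## 1 Introduction

Many optimization heuristics repeatedly replace a candidate solution by a better neighbouring one. The black box model of local search asks how much the neighbourhood structure alone can help. A graph $G$ is known, a function $f$ on its vertices is hidden, and an algorithm pays for each value of $f$ that it reads before naming a local minimum.

Two general algorithms date from the 1980s. Aldous [Ald83] samples random vertices and descends from the best one, which takes $O(\sqrt{N\Delta})$ queries. Llewellyn, Tovey, and Trick [LTT89] query a separator and recurse on one side. Each is essentially optimal on some graphs and very wasteful on others. Matching lower bounds have been proved one family at a time, and on an arbitrary graph the known randomized and quantum bounds differ by polynomial factors.

We show that a single combination of these two algorithms is nearly optimal on every graph of small degree. This is the usual regime in combinatorial optimization, where each of exponentially many solutions has polynomially many neighbours, so that $\Delta=\mathrm{polylog}\,N$.

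**Local search in rounds.** When evaluations run in parallel, the number of batches also matters. Brânzei and Li [BL22] studied the trade-off between rounds and queries on grids, and asked which graph parameters govern it in general. We answer this question for every number of rounds.

**Roadmap to the paper.** Section 2 gives the model, Section 3 the results, and Section 4 the related work. Section 5 explains the main ideas and Section 6 discusses what remains open. Complete proofs are in Appendices A–D.

## 2 Model

**Local search.** Let $G=(V,E)$ be a connected graph with $N\ge2$ vertices, maximum degree $\Delta$, and treewidth $\mathrm{tw}$. A query at $v$ returns $f(v)$. The task is to output a vertex whose value is at most that of each of its neighbours. Our algorithms break ties by a fixed order on $V$, so they may treat the values as distinct.

Throughout, $L=1+\ln N$. All implicit constants are absolute, and a tilde hides only powers of $L$.

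**Query complexity and rounds.** In each round an algorithm submits a batch of queries, chosen using the answers from earlier rounds. Let $D_k$ and $R_k$ be the deterministic and randomized query complexities on $G$ with at most $k$ rounds. Write $D=D_\infty$ and $R=R_\infty$, and let $Q$ be the quantum query complexity. Randomized and quantum algorithms must succeed with probability at least $2/3$ on every input. We count queries in the worst case, although our randomized lower bounds use only their expected number.

**Isoperimetric parameters.** For $A\subseteq V$, let $e(A)$ be the number of edges leaving $A$. For $X\subseteq V$, let $\pi_X(A)=|A\cap X|/|X|$.

A *profile* is a function $h:(0,1]\to(0,1]$ with $h(1)=1$ such that $h(x)$ and $x/h(x)$ are both nondecreasing. Define
$$
s_h=\max_{X\subseteq V,\ |X|\ge2}\ \ \min_{A\subseteq V:\ 0<\pi_X(A)\le 1/2}\ \frac{e(A)}{h(\pi_X(A))}.
$$
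We use the profiles
$$
h_k(x)=\min\{kx,\sqrt x\},\qquad h_\infty(x)=\sqrt x,\qquad h_Q(x)=x^{2/3},
$$
and call the resulting parameters $s_k$, $s_\infty$, and $s_Q$. Thus $s_\infty$ and $s_Q$ are the best constants in a two-dimensional and a three-dimensional isoperimetric inequality, over all choices of the terminal set $X$.

**Erasing a graph.** Let $b_k$ be the least $b$ such that all of $G$ can be deleted in $k$ stages, where each stage deletes at most $b$ vertices from every remaining component.

## 3 Our Results

**Theorem 1** (Randomized local search, many rounds). *For every graph and every $k\ge 60L$, including $k=\infty$,*
$$
\Omega\!\left(\frac{s_k}{\Delta L^{6}}\right)\le R_k\le O\big((s_k+\Delta)L^3\big).
$$
*The lower bound holds for all $k\ge1$.*

**Theorem 2** (Quantum local search). *For every graph,*
$$
\Omega\!\left(\frac{\sqrt{s_Q/\Delta}}{L^{7/2}}\right)\le Q\le O\big(\sqrt{s_Q+\Delta}\;L^{5/2}\big).
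$$

**Theorem 3** (Local search, few rounds). *For every graph and every finite $k\ge1$,*
$$
\frac{b_k}{8k^2L}\le R_k\le D_k\le k(\Delta+1)\,b_k,
\qquad\text{and}\qquad D_k=O(k^3L\,R_k).
$$

Together, Theorems 1 and 3 determine $R_k$ within a factor $\widetilde O(\Delta)$ for all $k$. The last part of Theorem 3 does not involve the degree. It says that with constantly many rounds, randomness saves at most a logarithmic factor on any graph.

The next theorem is also free of any loss in the degree.

**Theorem 4** (Treewidth). *For every graph and every $k$, including $k=\infty$,*
$$
R_k=\widetilde\Omega\big(\mathrm{tw}/k+\sqrt{\mathrm{tw}}\big),\qquad Q=\widetilde\Omega\big(\mathrm{tw}^{1/3}\big).
$$
*Consequently $D=\widetilde O(R^2)$ and $D=\widetilde O(Q^3)$ on every graph.*

The exponents cannot be improved. On the hypercube, $\mathrm{tw}$ and $D$ are $\widetilde\Theta(N)$, while $R=\widetilde O(N^{1/2})$ and $Q=\widetilde O(N^{1/3})$ [LTT89, Ald83, Aar06].

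The fully adaptive case has a description in terms of graph minors. A *bramble* is a family of connected vertex sets, any two of which intersect or are joined by an edge. Its *order* is the least size of a set meeting all its members. The maximum order of a bramble is $\mathrm{tw}+1$ [ST93].

The *fractional Hadwiger number* $\eta$, due to Seymour and to Fox [Fox11], is the largest total weight that can be placed on the members of a bramble so that each vertex carries weight at most $1$. By linear programming duality, it is the fractional version of the maximum order.

**Theorem 5** (Fractional Hadwiger number). *For every graph, $\widetilde\Omega(\eta/\Delta)\le R\le\widetilde O(\Delta\eta)$.*

**Corollary 6.**

1. *If $\Delta=\mathrm{polylog}\,N$, then $\widetilde\Omega(R^{1/2})\le Q\le\widetilde O(R^{2/3})$.*
2. *Given $G$, one can estimate $R$, $Q$, and $R_k$ for $k\ge60L$ within a factor $\widetilde O(\Delta)$ in polynomial time.*

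So on graphs of small degree the quantum speedup is always at least a power $3/2$ and at most quadratic, up to logarithms. The hypercube and the planar grid attain the two extremes.

| Bounded degree | Earlier lower bound | Earlier upper bound | This paper |
|---|---|---|---|
| Constant $k$ | $\Omega(N^{1/k})$ [BPP26] | $O(N^{1/k}\mathrm{tw}^{1-1/k})$ [BPP26] | $\widetilde\Theta(b_k)$ |
| $k\ge60L$ | $\Omega(\mathrm{tw}^{1/4})$ [BCR24] | $\widetilde O(\min\{\mathrm{tw},N/k+k\sqrt N\})$ [BPP26] | $\widetilde\Theta(s_k)$ |
| Fully adaptive | $\Omega(\mathrm{tw}^{1/4})$ [BCR24] | $\widetilde O(\min\{\mathrm{tw},\sqrt N\})$ [SS04, Ald83] | $\widetilde\Theta(s_\infty)=\widetilde\Theta(\eta)$ |
| Quantum | $\widetilde\Omega(\mathrm{tw}^{1/8})$ [SS04] | $O(N^{1/3})$ [Aar06] | $\widetilde\Theta(\sqrt{s_Q})$ |

*Table 1. Local search on general graphs. The first three rows are randomized.*

**Examples.** On hypercubes and bounded-degree expanders we get $R_k=\widetilde\Theta(N/k+\sqrt N)$ for all $k$.

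On the grid $[\ell]^d$ with fixed $d\ge2$, take $X=V$. The inequality $e(A)=\Omega(|A|^{1-1/d})$ gives $R_k=\widetilde\Omega(\ell^{d-1}/k^{1-2/d})$. This matches the polynomial-round upper bound of [BL22] up to logarithms, including for $d=3$.

## 4 Related Work

**Special graphs.** Aldous [Ald83] proved the first strong randomized lower bound, on the hypercube. Aaronson [Aar06] introduced adversary arguments for local search, building on [Amb02]. Zhang [Zha09] and Sun and Yao [SY09] sharpened them for hypercubes and grids. Dinh and Russell [DR10] treated vertex-transitive graphs. A recent report [Sen26] announces $Q=\Theta(N^{1/3})$ for random regular graphs and certain expanders of high girth.

**General graphs.** Santha and Szegedy [SS04] worked with the separation number, which is within a constant factor of $\mathrm{tw}$ (see [HW17]). They proved $D=O((\mathrm{tw}+\Delta)L)$ and $Q=\Omega((\mathrm{tw}/\Delta)^{1/8}/L)$.

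Brânzei, Choo, and Recker [BCR24] proved $R=\Omega((\mathrm{tw}/\Delta)^{1/4})$ and asked whether the bounds in terms of separation number can be improved. They also gave a bound in terms of all-pairs congestion, which is nearly tight on expanders. Brânzei and Recker [BR24] gave a bound in terms of the mixing time of a reversible chain. Our hard distribution uses both low-congestion paths and a reversible chain, but at all scales at once.

**Rounds.** The model is from [BL22]. Brânzei, Panageas, and Paparas [BPP26] obtained the bounds for general graphs shown in Table 1.

**Techniques we build on.** Hiding the solution at the end of a path is classical [Ald83, HPV89]. Comparing two paths with a common prefix follows [Aar06, Zha09]. Jumping to the best point on the boundary of a region is used in [Zha09, BL22]. Our count of the progress made by one query is a version of the quantity $\Gamma$ in [BL22]. Walks that are unpredictable at many scales [BPP98] were used for lower bounds in the plane in [BM20]; see also [SY09].

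Our routing argument uses flow–metric duality and spreading metrics [LR99, ENRS00], together with the random partition of [CKR05]. We also use Nash's method for heat kernel bounds [Nas58] and Khas'minskii's moment argument [Kha59]. The versions we need are proved below.

## 5 Local Search

### 5.1 Upper bound overview

Consider the fully adaptive case on a graph of bounded degree. Applying the definition of $s_\infty$ greedily covers the graph by cells, each with at most half of the vertices, whose boundary sizes $\beta_i$ satisfy $\sum_i\beta_i^2=\widetilde O(s_\infty^2)$.

Querying the boundary of the current cell either finds a better vertex or traps a local minimum inside the cell. The warm start samples each boundary vertex of cell $i$ with probability about $\beta_i/s_\infty$, in proportion to the cost of a step that arrives there. The sample and the descent that follows then both cost $\widetilde O(s_\infty)$. We recurse only in the cell where the descent stops.

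### 5.2 Lower bound overview

**Choice of random walk.** An isoperimetric inequality yields, for each scale $x$, a low-congestion routing that spreads every terminal over an $x$ fraction of the terminals. Nesting these routings would multiply their losses. We instead run them side by side, as the jumps of one reversible Markov chain, with large scales used less often. The congestions then add. The Dirichlet forms add as well, so no scale can undo the spreading produced by another.

**Measuring the progress.** We cut the trajectory into $T$ segments and compare it with a copy that is resampled after segment $i$. A correct algorithm must separate the two for a constant fraction of the indices $i$. Each round gains one index for free, and each query gains very little beyond that.

### 5.3 Overview for few rounds

We view the probabilities with which a randomized algorithm queries the vertices as lengths. The algorithm is unlikely to notice a short extension of the hidden path. Cutting the graph into pieces of small diameter therefore turns its query probabilities into deterministic separators.

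## 6 Discussion

The main remaining question is a characterization for graphs of large degree. Our formulas need some dependence on $\Delta$: the complete graph has $s_\infty=\Theta(N^{3/2})$ but $R=\Theta(N)$. We have not tried to optimize the powers of $L$.

## A Algorithm for Local Search in Many Rounds

**Notation.** Fix a profile $h$ and let $M=\max\{s_h,\Delta\}$. For $B\subseteq U\subseteq V$, let $e_U(B)$ be the number of edges between $B$ and $U\setminus B$.

**Lemma 7.** *Every $U\subseteq V$ with $|U|\ge2$ is a union of sets $B_i$, called cells, for which there are numbers $a_i\in(0,1]$ with*
$$
|B_i|\le|U|/2,\qquad e_U(B_i)\le M\,h(a_i),\qquad \sum_i a_i\le L.
$$

*Proof.* We choose the cells one at a time. Let $X$ be the part of $U$ not yet covered. If $|X|=1$, take the cell $X$ with $a=1$.

If $|X|\ge2$, there is a set $A$ with $0<\pi_X(A)\le1/2$ and $e(A)\le s_h\,h(\pi_X(A))$. Take the cell $B$ to be the smaller of $U\cap A$ and $U\setminus A$, and let $a=\pi_X(B)$. In either case $a\ge\pi_X(A)$, so $e_U(B)\le e(A)\le Mh(a)$.

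A cell that reduces the number of uncovered vertices from $n$ to $n'$ has $a=(n-n')/n\le\sum_{j=n'+1}^n1/j$. Hence $\sum_i a_i\le L$. ∎

Given such a cover, let $\Gamma_i$ be the set of vertices of $U\setminus B_i$ with a neighbour in $B_i$. Then $|\Gamma_i|\le Mh(a_i)$. Put $\tau_i=a_i/h(a_i)\le1$.

**Algorithm 1.** Start with $U=V$ and any vertex $y$. While $|U|\ge2$, run the following *phase*. When $|U|=1$, output $y$.

1. Cover $U$ as in Lemma 7. For $v\in U$ let $w(v)=\max\{\tau_i:v\in\Gamma_i\}$, or $0$ if $v$ lies in no $\Gamma_i$.
2. Sample each $v\in U$ independently with probability $w(v)$. Query the sample and $y$, and move $y$ to the lowest of these vertices.
3. Choose $i$ with $y\in B_i$ and query $\Gamma_i$. We call this a *step of weight $\tau_i$*. If $\Gamma_i$ contains a vertex lower than $y$, move $y$ to the lowest one and repeat item 3. Otherwise set $U=B_i$ and end the phase.

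**Lemma 8.** *Algorithm 1 outputs a local minimum after at most $2L$ phases. Given the earlier phases, each phase has a sample of expected size at most $ML$ and steps of expected total weight at most $2$.*

*Proof.* At all times $y$ lies in $U$ and is lower than every vertex outside $U$ that has a neighbour in $U$. Indeed, $f(y)$ never increases, and when $U$ becomes $B_i$ the only new such vertices are those of $\Gamma_i$. So $y$ is a local minimum once $U=\{y\}$. Each phase at least halves $|U|$.

The expected size of the sample is at most $\sum_i\tau_i|\Gamma_i|\le M\sum_ia_i\le ML$.

Let $Z$ be the set of vertices of $U$ that are lower than every sampled vertex. Then
$$
\mathbb E\,w(Z)\le\sum_{v\in U} w(v)\prod_{u\in U:\,f(u)<f(v)}(1-w(u))=\Pr[\text{the sample is nonempty}]\le1.
$$
Every step except the last moves $y$ to a new vertex $v\in Z$, and $w(v)$ is at least the weight of that step. The last step has weight at most $1$. ∎

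*Proof of the upper bound of Theorem 1.* For finite $k$, use the profile $h_{k'}$ with $k'=\lfloor k/(60L)\rfloor\ge1$. Since $h_{k'}\ge(k'/k)h_k$, we have $M=O(Ls_k+\Delta)$.

Here $\tau_i=\max\{1/k',\sqrt{a_i}\}$. A step therefore has weight at least $1/k'$ and makes at most $M\sqrt{a_i}\le M\tau_i$ queries. By Lemma 8, the expected number of rounds is at most $2L(1+2k')\le k/10$, and the expected number of queries is $O(ML^2)$. Stop the algorithm before it exceeds ten times either bound. By Markov's inequality, this happens with probability at most $1/5$.

For $k=\infty$, use $h_\infty$ and count only the queries. ∎

*Proof of the upper bound of Theorem 2.* Use $h_Q$, so that $\tau_i=a_i^{1/3}$ and $\sqrt{|\Gamma_i|}\le\sqrt M\,\tau_i$. The algorithm needs only the lowest vertex of each batch. For a batch of size $\beta$, this can be found with $O(L\sqrt\beta)$ quantum queries and error at most $N^{-3}/100$ [DH96]. An error-free run has at most $N+4L$ batches, so the total error is below $1/10$.

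By Lemma 8 and Jensen's inequality, an error-free phase has expected cost $O(L(\sqrt{ML}+\sqrt M))$. Sum over the phases and truncate as before. ∎

## B Randomized and Quantum Lower Bounds for Local Search

### B.1 Notation and Definitions

**Staircases.** Fix a start vertex $y_0$. A *staircase* $W=(P_1,\dots,P_T)$ is a sequence of simple paths, called segments. The first segment starts at $y_0$, and each later one starts where the previous one ends. A segment may consist of a single vertex. Let $P_i^\circ$ be the vertex set of $P_i$ without its first vertex. Let $\mathrm{last}_W(v)$ be the largest $i$ with $v\in P_i^\circ$, or $0$ if there is none.

**Value function.** If $\mathrm{last}_W(v)=0$, let $f_W(v)$ be the distance in $G$ from $y_0$ to $v$. If $\mathrm{last}_W(v)=i>0$ and $v$ is $j$ steps along $P_i$, let $f_W(v)=-(iN+j)$.

The end of $W$ is the only local minimum of $f_W$. Any other vertex on $W$ is higher than the vertex following its last occurrence. A vertex off $W$ is higher than a neighbour closer to $y_0$.

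If $W$ and $W'$ share their first $i$ segments, then
$$
f_W(v)\ne f_{W'}(v)\quad\Longrightarrow\quad \mathrm{last}_W(v)>i\ \text{ or }\ \mathrm{last}_{W'}(v)>i. \tag{1}
$$

**Definition 9** (robust set). Let $X\subseteq V$ have size $n\ge2$, and write $\pi=\pi_X$. A vertex of $X$ is *$x$-stranded* by $S\subseteq V$ if it lies in $S$, or in a component $C$ of $G-S$ with $\pi(C)<x$. The set $X$ is *$(h,\sigma)$-robust* if, for all $S$ and all $x\in[1/n,1/2]$, the $x$-stranded vertices have $\pi$-measure at most
$$
\frac{|S|\,x}{\sigma\,h(x)}.
$$

Taking $S$ to be one vertex of $X$ shows that $\sigma\le n$.

**Lemma 10.** *For every profile $h$, the graph has*

1. *an $(h,\sigma)$-robust set with $\sigma=s_h/(2\Delta)$;*
2. *an $(h,\sigma)$-robust set with $\sigma=1/(2h(1/n))$, where $n=\mathrm{tw}+1$.*

*Proof.* For part 1, let $X$ attain $s_h$. Every $A$ with $0<\pi(A)\le x$ satisfies
$$
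e(A)\ge s_h\,h(\pi(A))\ge s_h\,\pi(A)\,h(x)/x.
$$
Sum this over the components of $G-S$ of measure in $(0,x)$ and over the singletons of $S\cap X$. The left sides add up to at most $2\Delta|S|$, which gives the claim.

For part 2, take a bramble of order $n=\mathrm{tw}+1$ [ST93], and let $X$ be a set of size $n$ meeting all its members. We show that at most $2|S|$ vertices are stranded. This is trivial if $|S|\ge n/2$.

If $|S|<n/2$, some member avoids $S$, and all such members lie in one component $C$ of $G-S$. The set $S\cup(X\cap C)$ meets every member, so $|X\cap C|\ge n-|S|>n/2$. Hence only the at most $|S|$ vertices of $X\setminus C$ can be stranded.

Finally, $x/h(x)\ge 1/(n\,h(1/n))$ for $x\ge1/n$, so $2|S|/n\le|S|x/(\sigma h(x))$. ∎

The lower bounds of Theorems 1, 2, and 4 will follow from Lemma 10 and the next statement.

**Proposition 11.** *If $G$ has an $(h_k,\sigma)$-robust set, then $R_k=\Omega(\sigma/L^6)$. If $G$ has an $(h_Q,\sigma)$-robust set, then $Q=\Omega(\sqrt\sigma/L^{7/2})$.*

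### B.2 Routing at One Scale

For vertex weights $w\ge0$, let $d_w(u,v)$ be the least total weight of a path from $u$ to $v$, counting both ends. In particular, $d_w(v,v)=w(v)$.

**Lemma 12.** *For all $w\ge0$ and $\delta>0$, there is a set $S$ with $|S|\le2L\,w(V)/\delta$ such that $d_w(u,v)\le\delta$ whenever $u$ and $v$, possibly equal, lie in the same component of $G-S$.*

*Proof.* Choose $\theta$ uniformly in $(0,\delta/2)$ and, independently, a uniformly random order on $V$. For each $v$, let $c(v)$ be the first vertex $c$ with $d_w(c,v)-w(v)\le\theta$. Such a vertex exists, since $c=v$ qualifies. Put $v$ in $S$ if $d_w(c(v),v)>\theta$.

Suppose $u,v\notin S$ are adjacent. Then $d_w(c(u),v)-w(v)\le d_w(c(u),u)\le\theta$, so $c(v)$ comes no later than $c(u)$. By symmetry, $c(u)=c(v)$. Each component of $G-S$ is thus within distance $\theta$ of a single vertex, which gives the distance bound.

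Now fix $v$ and list the vertices as $c_1,\dots,c_N$ by increasing $d_w(c_j,v)$. The event that $v\in S$ and $c(v)=c_j$ requires $\theta$ to lie in an interval of length $w(v)$. It also requires $c_j$ to precede $c_1,\dots,c_{j-1}$. So it has probability at most $2w(v)/(\delta j)$. Summing over $j$ and $v$ gives $\mathbb E|S|\le2Lw(V)/\delta$. ∎

Write $P^-$ and $P^+$ for the first and last vertices of a path $P$.

**Lemma 13.** *Let $X$ be $(h,\sigma)$-robust and let $x\in[1/n,1/2]$. There is a distribution on simple paths $P$ with both ends in $X$ such that:*

1. *$P^-$ is uniform on $X$;*
2. *$\Pr[P^+=v\mid P^-=u]\le1/(nx)$ for all $u,v\in X$;*
3. *$\Pr[v\in P]\le 2L^2x/(\sigma h(x))$ for all $v\in V$.*

*Proof.* Let $\beta=2Lx/(\sigma h(x))$. The distributions with properties 1 and 2 form a compact convex set. By the minimax theorem, it suffices to show that for each $w\ge0$ with $w(V)=1$, one of them has $\mathbb E\,w(P)\le\beta L$.

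For $u\in X$, let $\rho(u)$ be the least radius for which the ball $\{v:d_w(u,v)\le\rho(u)\}$ has measure at least $x$. Choose $u$ uniformly from $X$, choose $v$ uniformly from the vertices of $X$ in this ball, and join them by a lightest path. Properties 1 and 2 hold, and $w(P)\le\rho(u)$.

Given $\delta>0$, take $S$ from Lemma 12. Every $u$ with $\rho(u)>\delta$ is $x$-stranded by $S$, so $\pi\{\rho>\delta\}\le\beta/\delta$. The $j$-th largest value of $\rho$ is therefore at most $\beta n/j$. Hence the mean of $\rho$ is at most $\beta L$. ∎

### B.3 The Random Walk

Let $X$ be $(h,\sigma)$-robust. For $1\le j\le\lfloor\log_2n\rfloor$, put $x_j=2^{-j}$ and $\lambda_j=L\,h(x_j)/x_j$. Let $\mu_j$ be the distribution from Lemma 13 at scale $x_j$, and let $\bar\mu_j$ be its image under reversing paths. Define
$$
m=\sum_j\lambda_j(\mu_j+\bar\mu_j),\qquad \kappa=6L^4/\sigma.
$$

Let $(Y_t)$ be the following continuous-time Markov chain on $X$. From state $u$, it uses each path $P$ with $P^-=u$ at rate $n\,m(P)$, and jumps to $P^+$. Since $m$ is invariant under reversal, the transition probabilities $p_t(u,v)$ are symmetric and $\pi$ is stationary.

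There are at most $1.5L$ scales, so property 3 gives
$$
\sum_{P\ni v}m(P)\le\kappa\qquad\text{for all }v\in V. \tag{2}
$$

**Lemma 14.** *If $x\in(0,1]$ and $t\ge x/h(x)$, then $p_t(u,v)\le 6/(nx)$ for all $u,v\in X$.*

*Proof.* The claim is trivial if $x<2/n$. Otherwise choose $j$ with $x/2\le x_j\le x$.

Fix $u$. Let $g_t(v)=n\,p_t(u,v)$ and $\phi_u(t)=\mathbb E_\pi[g_t^2]$. Then $g_t\ge0$, $\mathbb E_\pi g_t=1$, and $\phi_u(0)=n$. The forward equation and the symmetry of $m$ give
$$
\phi_u'(t)=-\sum_Pm(P)\big(g_t(P^-)-g_t(P^+)\big)^2\le-2\lambda_j\,\mathbb E_{\mu_j}\big(g_t(P^-)-g_t(P^+)\big)^2 .
$$
By property 2, $\mathbb E_{\mu_j}[g_t(P^+)\mid P^-]\le1/x_j$. Together with property 1, this yields
$$
\mathbb E_{\mu_j}\big(g_t(P^-)-g_t(P^+)\big)^2\ge\phi_u(t)-2\,\mathbb E_{\mu_j}\big[g_t(P^-)g_t(P^+)\big]\ge\phi_u(t)-2/x_j .
$$
It follows that $\phi_u(t)\le2/x_j+ne^{-2\lambda_jt}$.

By symmetry and the Cauchy–Schwarz inequality,
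$$
n\,p_t(u,v)=n\sum_zp_{t/2}(u,z)\,p_{t/2}(v,z)\le\sqrt{\phi_u(t/2)\,\phi_v(t/2)}\le 2/x_j+ne^{-\lambda_jt}.
$$
If $t\ge x/h(x)\ge x_j/h(x_j)$, then $\lambda_jt\ge L$. The right side is then at most $2/x_j+1\le6/x$. ∎

**The hard distribution.** Fix an integer $T$ and start the chain at some $y_0\in X$. Let $P_i$ be obtained by concatenating the paths used during the time interval $((i-1)/T,\,i/T]$ and erasing loops. This defines a random staircase $W=(P_1,\dots,P_T)$ that ends at $Y_1$. Let $\mathcal F_i$ denote its first $i$ segments.

If $v\in P_{i+r}^\circ$, then some jump in the corresponding time interval uses a path through $v$. Given $\mathcal F_i$, the expected number of such jumps is
$$
\int_{(r-1)/T}^{r/T}\ \sum_{P\ni v}p_t(Y_{i/T},P^-)\,n\,m(P)\,dt .
$$
So by (2) and Lemma 14, for $x\in(0,1]$,
$$
\Pr[v\in P_{i+r}^\circ\mid\mathcal F_i]\le\frac{6\kappa}{Tx}\qquad\text{whenever }\ \frac{x}{h(x)}\le\frac{r-1}{T}. \tag{3}
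$$

### B.4 Measuring the Progress

Let $\Pr_i$ and $\mathbb E_i$ refer to a pair $(W,W')$ of staircases from the hard distribution that share their first $i$ segments and are conditionally independent afterwards. This pair is exchangeable. The symbols $P_j$ always denote segments of $W$.

Suppose the positive numbers $\gamma(r)$ satisfy $\Pr[v\in P^\circ_{i+r}\mid\mathcal F_i]\le\gamma(r)$ for all $v$ and $i$. Put $H(r)=\sum_{r'=r}^T\gamma(r')$.

**Lemma 15.** *Let $c(W',v)\ge0$ satisfy $\sum_vc(W',v)\le q$ for every $W'$. Then for $1\le r\le T$,*
$$
\sum_{i=0}^{T-r}\mathbb E_i\sum_vc(W',v)\,\mathbf 1[v\in P_{i+r}^\circ]\le2qL\,H(r).
$$

*Proof.* Let $z_i(v)=\Pr[v\in P_{i+r}^\circ\mid\mathcal F_i]$, which is a function of the first $i$ segments. Let $Z_v=\sum_{i=0}^{T-r}z_i(v)$. Conditioning each term on $W'$ shows that the left side equals $\mathbb E\sum_vc(W',v)Z_v(W')$. This is at most $q\,\mathbb E\max_vZ_v$.

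For each $i$, the tower property gives
$$
\mathbb E\Big[\sum_{i'\ge i}z_{i'}(v)\ \Big|\ \mathcal F_i\Big]=\sum_{i'\ge i}\Pr[v\in P_{i'+r}^\circ\mid\mathcal F_i]\le H(r).
$$
For each integer $a\ge1$ we have $Z_v^a\le a!\sum_{i_1\le\dots\le i_a}z_{i_1}(v)\cdots z_{i_a}(v)$. Apply the last display to the sums over $i_a,i_{a-1},\dots,i_1$ in turn. This gives $\mathbb EZ_v^a\le a!\,H(r)^a$, and hence $\mathbb E\exp(Z_v/(2H(r)))\le2$.

By Jensen's inequality, $\mathbb E\max_vZ_v\le2H(r)\ln(2N)\le2L\,H(r)$. ∎

In proving Proposition 11 we may assume $\sigma\ge96$, since otherwise the bounds are trivial. Then $n\ge96$. Both profiles used below satisfy $x/h(x)\le1/2$ at $x=1/8$. So Lemma 14 gives $p_t(u,v)\le48/n\le1/2$ for $t\ge1/2$, and therefore
$$
\Pr\nolimits_i[W\text{ and }W'\text{ have different ends}]\ge1/2\qquad\text{for }0\le i\le T/2. \tag{4}
$$

### B.5 Randomized Lower Bound

*Proof of Proposition 11, first part.* We may assume $k\le N$. Indeed, an algorithm never needs more than $N$ rounds, and $h_N\le h_k$ for $k\ge N$.

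Let $T=48k$. Since $h_T\le48h_k$, the given set is $(h_T,\sigma/48)$-robust. Build the hard distribution from these parameters, so that $\kappa=O(L^4/\sigma)$. By (3) with $x=(r-1)^2/T^2$, we can take $\gamma(1)=1$ and $\gamma(r)=6\kappa T/(r-1)^2$ for $r\ge2$. Then
$$
\sum_{r=2}^TH(r)=\sum_{r=2}^T(r-1)\gamma(r)=O(\kappa TL).
$$

Consider a $k$-round algorithm with $q$ queries. Run it on $f_W$ and on $f_{W'}$ with the same coins. Let $\mathcal E_i$ be the event that some batch submitted in both runs contains a vertex $v$ with $\mathrm{last}_W(v)>i$.

When the two ends differ, both outputs are correct with probability at least $1/3$, and then the outputs differ. In that case there is a first round in which the runs receive different answers, and in that round they submit the same batch. By (1), (4), and exchangeability, $\Pr_i[\mathcal E_i]\ge1/12$ for $0\le i\le T/2$.

If $\mathcal E_i$ occurs, then at least one of the following holds:

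- (a) In the run on $f_W$, the maximum of $\mathrm{last}_W$ over some batch equals $i+1$.
- (b) The run on $f_{W'}$ queries a vertex of $P_{i+r}^\circ$ for some $r\ge2$.

For fixed $W$ and coins, (a) holds for at most $k$ values of $i$. The joint law of $W$ and the coins does not depend on $i$, so the probabilities of (a) sum to at most $k$.

For (b), apply Lemma 15 with $c(W',v)$ equal to the probability that the algorithm queries $v$ on input $f_{W'}$. Altogether,
$$
\frac T{24}\le\sum_{i\le T/2}\Pr\nolimits_i[\mathcal E_i]\le k+2qL\sum_{r=2}^TH(r)=\frac T{48}+O(q\kappa TL^2).
$$
Therefore $q=\Omega(1/(\kappa L^2))=\Omega(\sigma/L^6)$. ∎

### B.6 Quantum Lower Bound

*Proof of Proposition 11, second part.* Build the chain from $(h_Q,\sigma)$. We may assume $\kappa\le1$, since otherwise the bound is trivial. Let $T=\lceil\kappa^{-1/2}\rceil\le N$, so that $\kappa T^2\le4$. By (3) with $x=(r-1)^3/T^3$, we can take $\gamma(1)=1$ and $\gamma(r)=24/(r-1)^3$ for $r\ge2$. Hence $H(r)=O(1/r^2)$.

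Let $\psi_W$ be the current state of the algorithm on input $f_W$, with measurements deferred to the end. Let $\alpha_{W,v}$ be the norm of the component of $\psi_W$ whose query register holds $v$. Define
$$
\Phi=\sum_{0\le i\le T/2}\mathbb E_i\big[1-|\langle\psi_W,\psi_{W'}\rangle|\big].
$$
Initially $\Phi=0$. At the end, states for inputs with different unique minima have inner product at most $2\sqrt2/3$ in absolute value. So by (4), the final value of $\Phi$ is $\Omega(T)$.

Unitaries that do not depend on the input preserve $\Phi$. A query changes $\langle\psi_W,\psi_{W'}\rangle$ by at most $2\sum_v\alpha_{W,v}\alpha_{W',v}$, where the sum is over the vertices at which the two inputs differ. By (1) and exchangeability, a query therefore increases $\Phi$ by at most
$$
4\sum_{r=1}^T\ \sum_{i=0}^{T-r}\mathbb E_i\sum_v\mathbf 1[\mathrm{last}_W(v)=i+r]\ \alpha_{W,v}\,\alpha_{W',v}.
$$

Fix $r$. For given $W$ and $v$, at most one $i$ has $\mathrm{last}_W(v)=i+r$. Hence
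$$
\sum_i\mathbb E_i\sum_v\mathbf 1[\mathrm{last}_W(v)=i+r]\,\alpha_{W,v}^2\le1.
$$
By Lemma 15 with $c(W',v)=\alpha_{W',v}^2$ and $q=1$, the same sum with $\alpha_{W',v}^2$ in place of $\alpha_{W,v}^2$ is at most $2LH(r)$.

By the Cauchy–Schwarz inequality, a query increases $\Phi$ by at most $4\sum_{r=1}^T\sqrt{2LH(r)}=O(L^{3/2})$. Therefore $Q=\Omega(T/L^{3/2})=\Omega(\sqrt\sigma/L^{7/2})$. ∎

*Proof of the lower bounds of Theorems 1 and 2.* Combine Proposition 11 with part 1 of Lemma 10. ∎

*Proof of Theorem 4.* Let $n=\mathrm{tw}+1$. Part 2 of Lemma 10 gives $\sigma=\frac12\max\{n/k,\sqrt n\}$ for $h_k$ and $\sigma=\frac12n^{2/3}$ for $h_Q$. Proposition 11 gives the two lower bounds.

Staircases consisting of one edge out of a vertex of degree $\Delta$ encode unstructured search among $\Delta$ items. So $R=\Omega(\Delta)$ and $Q=\Omega(\sqrt\Delta)$. The last claim now follows from the bound $D=O((\mathrm{tw}+\Delta)L)$ of [SS04]. ∎

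## C Local Search in Few Rounds

Consider the following deterministic game. An evader starts at $y_0$. In round $j=1,\dots,k$, a pursuer names a set $S_j$. The evader then moves from $y_{j-1}$ to a vertex $y_j$, possibly the same one. The move must follow a simple path that avoids $S_1\cup\dots\cup S_{j-1}$, except perhaps at its first vertex. The pursuer wins if every neighbour of $y_k$ lies in $S_1\cup\dots\cup S_k$.

**Lemma 16.** *The pursuer can win with sets of size at most $8k^2L\,R_k$.*

*Proof.* Fix a $k$-round randomized algorithm with $q=R_k$ queries, and let $\delta=1/(4k)$. The pursuer builds a staircase whose segment $P_j$ runs from $y_{j-1}$ to $y_j$. Let $f_j$ be the value function of its first $j$ segments.

In round $j$, let $w_j(v)$ be the probability that the algorithm queries $v$ in round $j$ on input $f_{j-1}$. Put $\bar w_j=w_1+\dots+w_j$, so that $\bar w_j(V)\le kq$. The pursuer names the set $S_j$ that Lemma 12 gives for $\bar w_j$ and $\delta$. Its size is at most $8k^2Lq$.

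The segment $P_1$ is any simple path from $y_0$ to $y_1$. For $j\ge2$, the pursuer chooses $P_j$ so that
$$
\bar w_{j-1}(P_j^\circ)\le\delta. \tag{5}
$$
If $y_j=y_{j-1}$, a single vertex works. Otherwise, the second vertex $z$ of the evader's path lies in the same component of $G-S_{j-1}$ as $y_j$. Take a path from $z$ to $y_j$ of $\bar w_{j-1}$-weight at most $\delta$, prepend $y_{j-1}$, and erase loops.

Suppose some play ends with a neighbour $z$ of $y_k$ outside $S_k$. Then $\bar w_k(z)\le\delta$, so the segment $P_{k+1}=(y_k,z)$ also satisfies (5). Fix this play. Call the algorithm's coins *bad* if, for some $j\le k$, its round-$j$ batch on input $f_{j-1}$ meets some $P_i^\circ$ with $i>j$. The probability of bad coins is at most
$$
\sum_{i=2}^{k+1}\bar w_{i-1}(P_i^\circ)\le k\delta=1/4.
$$

For coins that are not bad, we claim that the runs on $f_j,\dots,f_{k+1}$ agree through round $j$. By induction, the runs on $f_{j-1},\dots,f_{k+1}$ submit the same batch in round $j$. That batch avoids every $P_i^\circ$ with $i>j$, so by (1) the functions $f_j,\dots,f_{k+1}$ agree on it.

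Thus the outputs on $f_k$ and $f_{k+1}$ agree with probability at least $3/4$. But these inputs have different unique minima, so the outputs differ with probability at least $1/3$. This is a contradiction. ∎

*Proof of Theorem 3.* Let $\beta=8k^2LR_k$ and fix the winning strategy from Lemma 16. The inequality $R_k\le D_k$ is immediate.

**The bound $b_k\le\beta$.** To each component $C$ remaining after $j-1$ stages, we attach a play of $j-1$ rounds in which $y_{j-1}\in C$ and $C$ avoids $S_1,\dots,S_{j-1}$. For $j<k$, stage $j$ deletes $S_j\cap C$. For each resulting component, we extend the play by moving the evader inside $C$ to a vertex of that component.

At stage $k$, suppose that $|C|\ge2$ and that some $z\in C$ lies outside $S_k$. Then the evader wins by moving to a neighbour of $z$ in $C$, which is impossible. So $|C|\le\beta$, and we delete all of $C$.

**The bound $D_k\le k\beta+1$.** In round $j$, query those vertices of $S_j$ to which the evader could legally move. In round $1$, also query $y_0$. Let $y_j$ be the lowest vertex queried so far. This is a legal move.

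Let $z$ be a neighbour of $y_k$, and take the first $j$ with $z\in S_j$. Concatenate moves $j,\dots,k$ with the edge to $z$, and erase loops. The result is a path from $y_{j-1}$ to $z$ that was legal in round $j$, so $z$ was queried. Hence $y_k$ is a local minimum.

**The bound $D_k\le k(\Delta+1)b_k$.** Follow an optimal way of erasing $G$. Maintain a remaining component $C$, initially $V$, that contains the lowest vertex queried so far and whose outside neighbours have all been queried.

In each round, query the set $S$ that is deleted from $C$, together with its neighbours. If the lowest vertex so far lies in $S$, it is a local minimum. Otherwise continue with the component of $C-S$ that contains it. In stage $k$ we have $S=C$, so the process ends by then. ∎

## D Fractional Hadwiger Number and Corollaries

*Proof of Theorem 5.* By Theorem 1, it suffices to show that $\widetilde\Omega(s_\infty/\Delta)\le\eta\le4ML$, where $M=\max\{s_\infty,\Delta\}$.

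**Upper bound on $\eta$.** Suppose $\eta>4ML$. Normalizing the optimal weights gives a random member $K$ of a bramble with $\Pr[v\in K]\le1/\eta$ for all $v$.

Start with $U=V$. As long as $|U|\ge2$, cover $U$ by Lemma 7 with the profile $h_\infty$. If some cell $B_i$ contains a member of the bramble, replace $U$ by $B_i$. Otherwise stop.

When $U$ is replaced, each member inside the old $U$ meets $B_i\cup\Gamma_i$. Being connected, it lies in $B_i$ or meets $\Gamma_i$. So each replacement lowers $\Pr[K\subseteq U]$ by at most $M/\eta$. There are at most $2L$ replacements, so at the end $\Pr[K\subseteq U]>1/2$. In particular $|U|\ge2$, and so no cell of the final cover contains a member.

Let $K,K'\subseteq U$ be members. Choose $v\in K$ equal or adjacent to a vertex of $K'$, and choose a cell $B_i\ni v$. Both members meet $B_i\cup\Gamma_i$ and neither lies in $B_i$, so both meet $\Gamma_i$. Taking $K$ and $K'$ independent gives
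$$
\frac14\le\sum_i\frac{|\Gamma_i|^2}{\eta^2}\le\frac{M^2L}{\eta^2}.
$$
This contradicts $\eta>4ML$.

**Lower bound on $\eta$.** Take the chain of Section B.3 for an $(h_\infty,\sigma)$-robust set with $\sigma=s_\infty/(2\Delta)$. Since $\eta\ge1$, we may assume $\kappa\le1/2$.

Start the chain from $\pi$ and run it for time $1$. Let $K$ consist of its starting point and all vertices on the paths it uses. Then $K$ is connected, and (2) gives $\Pr[v\in K]\le1/n+\kappa\le2\kappa$.

Let $T=\lceil\sqrt n\rceil$. Lemma 14 gives $p_{r/T}(u,u)=O((1+r)^{-2})$ for $0\le r\le2T$. For two independent runs $Y$ and $Y'$, let $Z$ count the pairs $(i,j)\in[T]^2$ with $Y_{i/T}=Y'_{j/T}$. Then $\mathbb EZ=T^2/n\ge1$. By the symmetry of $p_t$,
$$
\mathbb EZ^2=\frac1{n^2}\sum_{i,i',j,j'}\ \sum_{u\in X}p_{(|i-i'|+|j-j'|)/T}(u,u)\le O\Big(\frac{T^2}n\Big)\sum_{r,r'=0}^{T}\frac1{(1+r+r')^2}=O(L).
$$
So two independent copies of $K$ intersect with probability at least $(\mathbb EZ)^2/\mathbb EZ^2\ge c/L$, for a constant $c>0$.

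Take $\nu=\lceil1/\kappa\rceil$ independent copies. By Chernoff's bound, with probability at least $1-c/(2L)$ every vertex lies in $O(L)$ of them. Hence some outcome has this property and also has at least a $c/(2L)$ fraction of intersecting pairs. Its intersection graph has average degree $\Omega(\nu/L)$.

A graph of average degree $d$ has a complete minor of order $\Omega(d/\sqrt{\log(d+2)})$ [Kos84, Tho84]. Take the union of the copies in each branch set of such a minor. This gives $\Omega(\nu/L^{3/2})$ connected, pairwise intersecting sets, with each vertex in $O(L)$ of them. Giving them equal weights shows that $\eta=\Omega(\nu/L^{5/2})=\widetilde\Omega(s_\infty/\Delta)$. ∎

*Proof of Corollary 6.* For part 1, the inequality $h_Q\le h_\infty$ gives $s_\infty\le s_Q$. Next let $X$ attain $s_Q$. Every $A$ with $0<\pi_X(A)\le1/2$ has $e(A)\ge1$, and so
$$
e(A)\ge e(A)^{3/4}\ge s_Q^{3/4}\sqrt{\pi_X(A)}.
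$$
Thus $s_\infty\le s_Q\le s_\infty^{4/3}$, and Theorems 1 and 2 give the claim.

For part 2, we use the following theorem of Räcke [Räc08]. In polynomial time one can compute a distribution on polynomially many edge-weighted trees with leaf set $V$, with this property for every $A\subseteq V$: the cheapest cut separating $A$ from $V\setminus A$ has weight at least $e(A)$ in each tree, and weight $O(L)\,e(A)$ on average.

Given $X$, dynamic programming finds the cheapest cut in each tree for each value of $|A\cap X|$. So the greedy step of Lemma 7 can be carried out in polynomial time, with a loss of $O(L)$ in the bound on $e(A)$.

We then make the cells disjoint. For overlapping cells $B$ and $B'$,
$$
e_U(B\setminus B')+e_U(B'\setminus B)\le e_U(B)+e_U(B').
$$
So the overlap can be removed from one of them without increasing its boundary. Each removal lowers the total size of the cells, so this takes polynomial time. Recursing in every nonempty cell gives a hierarchy of $O(N)$ sets.

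Let $M'\ge\Delta$ be the least number such that $e_U(B_i)\le M'h(a_i)$ throughout the hierarchy, where $h$ is the profile used in Appendix A. Then $M'=O(Ls_h+\Delta)$, and the analysis of Algorithm 1 holds with $M'$ in place of $M$.

Combining this with the lower bounds gives $R_k=\widetilde O(M')$ and $M'=\widetilde O(\Delta R_k)$ in the randomized case. In the quantum case it gives $Q=\widetilde O(\sqrt{M'})$ and $\sqrt{M'}=\widetilde O(\sqrt\Delta\,Q)$. So $M'$ and $\sqrt{M'}$ are the required estimates. ∎
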